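\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\Cc}{\mathcal C}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\jap}[1]{\langle #1\rangle}
\renewcommand{\vec}[1]{\bm{#1}}
\DeclareMathOperator{\sech}{sech}

\title[Solitary waves and vortex breakdown]{Bifurcation analysis for solitary waves and vortex breakdown on columnar vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider axisymmetric solitary waves on a columnar vortex in an ideal fluid filling all of space. For every column with bounded, nonincreasing vorticity and finite circulation, including the Rankine and Lamb--Oseen vortices, we construct a connected set of solitary waves of the Euler equations in which every supercritical speed occurs. It starts with the long waves predicted by Leibovich in 1970, passes through a wave with a stagnation point on the axis, contains waves with a bubble of recirculating fluid, and ends at a Hicks--Moffatt spherical vortex. The speed at which stagnation sets in is bounded explicitly. The proof combines a lift to five dimensions with global bifurcation theory in a cone.
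\end{abstract}
\maketitle

\section{Introduction}
Waves on a columnar vortex have been studied since Kelvin \cite{Kelvin} computed the normal modes of the Rankine vortex. The axisymmetric modes travel along the core with speeds up to a critical value $c_*$, which is approached by long waves. Their nonlinear counterparts are closely tied to \emph{vortex breakdown}, the appearance of a stagnation point on the axis of a swirling flow, followed by a region of reversed flow. Benjamin \cite{Ben62,Ben67} explained breakdown in terms of such waves and derived solitary waves in a pipe by a formal long-wave expansion. In an unbounded fluid the dispersion relation has a logarithmic singularity, and Leibovich \cite{Lei} arrived instead at a nonlocal model equation, which predicts solitary waves with speeds slightly above $c_*$; see also \cite{LR,Pri}. Leibovich and Kribus \cite{LK} later followed solitary waves in a pipe numerically and found that they develop a stagnation point and then a bubble. An asymptotic description of waves with bubbles is given in \cite{DG}.

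Much less has been proved. Fraenkel \cite{Fra67} analysed the columnar conjugate flows in Benjamin's theory, and Wang and Rusak \cite{WR} studied breakdown in a pipe of finite length by variational methods. Stability and instability of columns are treated in \cite{AO,GS}. There is a large theory of vortex rings in a fluid which is otherwise irrotational (see for example \cite{AF,Ni,QZ,RS}), and a global theory of planar solitary waves in stratified channels \cite{AT,BBT,CWW}. Planar solitary water waves with stagnation points were constructed in \cite{KKL}. To our knowledge, however, it has remained open whether a vortex in unbounded fluid carries exact solitary waves at all, even small ones, and whether solitary waves on a vortex do grow until the flow breaks down.

In this paper, we answer both questions for all columns of finite circulation whose Rayleigh discriminant is bounded and nonincreasing. Monotone solitary waves of speed $c$ exist if and only if $c>c_*$, and one connected set of them contains all these speeds. As $c\downarrow c_*$, the waves take a $\sech^2$ profile with logarithmically corrected scaling. A stagnation point forms on the axis at a speed with
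\[
c_*^2<c^2<2\int_0^\infty\frac{V(r)^2}{r}\,dr,
\]
where $V$ is the swirl velocity of the column, and every wave at or beyond the upper bound carries a bubble. As $c\to\infty$, the bubble becomes one of the spherical vortices of Hicks \cite{Hicks} and Moffatt \cite{Mof}. We also obtain the transition to breakdown in a pipe.

Our starting point is the approach of Erhardt, Wahl\'en and Weber \cite{EWW} to periodic capillary waves on swirling jets. They use Ni's substitution \cite{Ni} to view the Bragg--Hawthorne equation as a regular equation in five dimensions, and apply global bifurcation theory to a formulation of type identity plus compact which tolerates stagnation points. For our problem the lift has a second benefit: the lifted nonlinearity is monotone in the distance to the axis. This locates the first stagnation point and prevents the core from escaping in the radial direction. The truncation of the problem and the use of the flow force to recover compactness follow ideas from the planar theory \cite{AT,BBT,CWW}. In contrast to that theory, there is no spectral gap, the critical mode is not square integrable, and the estimates have to be uniform as $c\to\infty$.

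The paper is arranged as follows. Section~\ref{sec:problem} introduces the equations. In Section~\ref{sec:prelim} we pass to five dimensions, define $c_*$ and set up compact approximate problems. Section~\ref{sec:apriori} contains the a priori estimates, among them the condition for breakdown, Theorem~\ref{thm:breakdown}. The two limits are identified in Section~\ref{sec:limits}; see Theorems~\ref{thm:small} and~\ref{thm:large}. The main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:global}.

We assume that the column has no axial shear. Inside a bubble the vorticity is not determined by the flow at infinity, and we work with one particular choice; the waves up to and including the first stagnation do not depend on it. Uniqueness and stability of the waves are not addressed.

\section{Description of the problem}\label{sec:problem}
We consider the incompressible Euler equations
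\begin{equation}\label{euler}
\partial_t\vec u+(\vec u\cdot\nabla)\vec u=-\nabla p,\qquad\nabla\cdot\vec u=0\qquad\text{in }\R^3
\end{equation}
and use cylindrical coordinates $(r,\vartheta,z)$. A columnar vortex is a steady solution $V(r)\vec e_\vartheta$. We write $rV(r)=\Gamma(r^2)$, so that the vorticity is $2\Gamma'(r^2)$ and the Rayleigh discriminant is $\Phi(r^2)$, where $\Phi(s)=4\Gamma(s)\Gamma'(s)/s$. Throughout the paper we assume that
\begin{equation}\label{ass}
\Phi\text{ is bounded and nonincreasing},\qquad 0<\int_0^\infty s\Phi(s)\,ds<\infty .
\end{equation}
The integral equals $2\Gamma(\infty)^2$, and $\Gamma(s)/s$ is the mean of $\Gamma'$ over $(0,s)$. Hence \eqref{ass} holds for every nontrivial column with bounded, nonincreasing vorticity and finite circulation. Jumps are allowed; we take $\Phi$ right-continuous on $[0,\infty)$ and put $\Phi_0=\Phi(0)>0$. Note that $0\le\Phi(s)\le C(1+s)^{-2}$.

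We look for axisymmetric solutions travelling along the axis with speed $c>0$, and write $z$ for $z-ct$. Let $cS/2$ be Stokes' stream function in the moving frame, so that $S=r^2$ for the column. The angular momentum and the Bernoulli function are constant on streamlines, and reading them off at infinity gives
\begin{equation}\label{vel}
\vec u=\frac{cS_z}{2r}\vec e_r+\frac{\Gamma(S)}r\vec e_\vartheta+\Big(c-\frac{cS_r}{2r}\Big)\vec e_z,\qquad
p+\frac12|\vec u-c\vec e_z|^2=\frac14\int_0^S\Phi(s)\,ds .
\end{equation}
For such fields \eqref{euler} reduces to the Bragg--Hawthorne equation
\begin{equation}\label{BH}
c^2\Big(S_{rr}-\frac1rS_r+S_{zz}\Big)=(r^2-S)\Phi(S).
\end{equation}
Streamlines with $S<0$ do not come from infinity. On them we continue the angular momentum and the Bernoulli function linearly, that is,
\begin{equation}\label{ext}
\Phi(s)=\Phi_0,\qquad\Gamma(s)=\tfrac12\sqrt{\Phi_0}\,s\qquad\text{for }s<0 .
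\end{equation}
Then $\Gamma(s)=s\big(\frac12\int_0^1\tau\Phi(s\tau)\,d\tau\big)^{1/2}$ on all of $\R$, and consequently $\Gamma'^2\le\Phi/4$.

\section{Preliminaries}\label{sec:prelim}
\subsection{The equation in five dimensions}
As in \cite{EWW,Ni}, we factor out $r^2$ and write
\[
S=r^2(1-\psi).
\]
We regard $\psi$ as a function of $X=(x,z)\in\R^4\times\R$ with $r=|x|$. Then \eqref{BH} becomes
\begin{equation}\label{main}
-c^2\Delta\psi=\Phi\big(r^2(1-\psi)\big)\psi\qquad\text{in }\R^5 .
\end{equation}
Let $\K$ be the cone of continuous functions $\psi(r,z)\ge0$ which tend to zero at infinity, are even in $z$, and are nonincreasing in $r$ and in $|z|$. We equip it with the supremum norm. A \emph{solitary wave} is a pair $(c,\psi)$ with $c>0$ and $\psi\in\K\setminus\{0\}$ which solves \eqref{main} in the sense of distributions. Its \emph{amplitude} is $a=\psi(0)=\max\psi$.

By elliptic regularity, $\psi\in W^{2,p}_\loc$ for all $p<\infty$. The velocity
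\begin{equation}\label{vel2}
\vec u=-\frac c2r\psi_z\vec e_r+\frac{\Gamma(S)}r\vec e_\vartheta+c\Big(\psi+\frac r2\psi_r\Big)\vec e_z
\end{equation}
is therefore continuous, belongs to $W^{1,p}_\loc(\R^3)$ for all $p<\infty$, and solves \eqref{euler} almost everywhere. It is of class $C^1$ if $\Phi$ is Lipschitz continuous, and smooth if $a\le1$ and $\Phi$ is smooth on $[0,\infty)$.

We write $\jap{\cdot}=(1+|\cdot|^2)^{1/2}$, and $N(X)=(8\pi^2|X|^3)^{-1}$ for the Newtonian kernel. We also fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{The critical speed}
Put $q(x)=\Phi(|x|^2)$, so that $q\in L^1\cap L^\infty(\R^4)$, and define
\[
c_*^2=\sup_{0\ne v\in\dot H^1(\R^4)}\frac{\int qv^2\,dx}{\int|\nabla v|^2\,dx}.
\]
By scaling,
\begin{equation}\label{poinc}
\int_{\R^4}\Phi(\theta r^2)v^2\,dx\le\frac{c_*^2}\theta\int_{\R^4}|\nabla v|^2\,dx\qquad\text{for }\theta>0 .
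\end{equation}
Since $q\in L^2(\R^4)$, the supremum is attained by a positive radial function $\varphi$, which solves $-c_*^2\Delta_x\varphi=q\varphi$. We normalise $\varphi(0)=1$. The quantity $-r^3\varphi'=c_*^{-2}\int_0^rq\varphi t^3\,dt$ increases to a limit $2\alpha\in(0,\infty)$. Thus $\varphi$ is decreasing, and
\begin{equation}\label{alpha}
r^2\varphi\le\alpha,\qquad\lim_{r\to\infty}r^2\varphi=\alpha,\qquad\int_{\R^4}q\varphi\,dx=4\pi^2\alpha c_*^2 .
\end{equation}

\begin{lemma}\label{lem:liouville}
Let $0<c\le c_*$, let $Q\in L^\infty(\R^5)$ satisfy $Q\ge q$, and let $v>0$ solve $-c^2\Delta v=Qv$ in $\R^5$. Then $c=c_*$, $Q=q$, and $v$ is a multiple of $\varphi$. Moreover, $Q<\Phi(r^2(1-v))$ on a set of positive measure.
\end{lemma}
\begin{proof}
Let $\xi=\chi(|X|/R)$ and $\zeta=\varphi\xi$. Integrating by parts with the equations for $v$ and $\varphi$, we find
\[
\int v^2\Big|\nabla\frac\zeta v\Big|^2dX+\int\Big(\frac Q{c^2}-\frac q{c_*^2}\Big)\zeta^2\,dX=\int\varphi^2|\nabla\xi|^2\,dX\le C\frac{\log R}R .
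\]
Letting $R\to\infty$ proves the first assertion. Next choose $s_0>0$ in the support of the measure $-d\Phi$. The open set $\{r^2(1-v)<s_0<r^2\}$ is nonempty, and on it $\Phi(r^2(1-v))>q$.
\end{proof}

\begin{lemma}\label{lem:basic}
Every solitary wave satisfies $c>c_*$, $\psi>0$, $\psi_r<0$ for $r>0$, and $\psi_z<0$ for $z>0$. With a constant depending on the wave,
\begin{equation}\label{decay}
\psi+\jap r|\nabla\psi|\le C\jap X^{-3}.
\end{equation}
With an absolute constant,
\begin{equation}\label{energy}
\|\vec u-V\vec e_\vartheta\|_{L^2(\R^3)}^2\le C\int_{\R^5}\Phi(S)\psi^2\,dX=Cc^2\int_{\R^5}|\nabla\psi|^2\,dX<\infty .
\end{equation}
\end{lemma}
\begin{proof}
Harnack's inequality gives $\psi>0$, and then Lemma~\ref{lem:liouville} gives $c>c_*$. By \eqref{ass} and \eqref{ext}, $\Phi(r^2(1-t))$ is nondecreasing in $t$ and nonincreasing in $r$. The right-hand side of \eqref{main} is therefore nonincreasing in $r$ and in $|z|$. Hence $\psi_{x_1}$ and $\psi_z$ are subharmonic in $\{x_1>0\}$ and $\{z>0\}$, respectively. They are nonpositive there and do not vanish identically, so they are negative.

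Choose $\theta\in(0,1)$ with $\theta c^2>c_*^2$, and let $h$ be the regular radial solution of $\theta c^2\Delta_xh+qh=0$ with $h(0)=1$. As long as $h>0$,
\[
r^3(h'\varphi-h\varphi')=\Big(\frac1{c_*^2}-\frac1{\theta c^2}\Big)\int_0^rqh\varphi t^3\,dt>0 .
\]
Thus $h\ge\varphi$ everywhere. It follows that $h$ decreases and that $r^3h'$ is bounded. Letting $r\to\infty$ in the identity shows that $h(\infty)>0$. So $\tilde h(x)=h(\sqrt\theta x)$ lies between two positive constants. Outside a large ball we have $\psi\le1-\theta$, and therefore
\[
c^2\nabla\cdot\big(\tilde h^2\nabla(\psi/\tilde h)\big)=\big(\Phi(\theta r^2)-\Phi(S)\big)\tilde h\psi\ge0 .
\]
The Green function of a uniformly elliptic operator in divergence form on $\R^5$ is comparable to $N$, see \cite{LSW}. The maximum principle thus yields $\psi\le C\jap X^{-3}$. Since $|\Delta\psi|\le C\jap r^{-4}\psi$, interior estimates on balls of radius $\jap r/4$ complete the proof of \eqref{decay}.

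The equality in \eqref{energy} follows on testing \eqref{main} with $\psi$. The inequality follows from \eqref{vel2}, the identity
\[
r\big(r^2\psi_z^2+(2\psi+r\psi_r)^2\big)=r^3|\nabla\psi|^2+(2r^2\psi^2)_r,
\]
and the bound $|\Gamma(S)-\Gamma(r^2)|^2\le\frac14\Phi(S)r^4\psi^2$.
\end{proof}

\subsection{Reformulation}
Equation \eqref{main} is invariant under translations in $z$, and its nonlinearity may be discontinuous. To obtain problems of the form identity plus compact, we set, for $n\in\N$,
\[
\Phi_n(s)=n\int_0^{1/n}\Phi(s_++\tau)\,d\tau,\qquad Q_n(X,t)=\chi\Big(\frac rn\Big)\chi\Big(\frac{|z|}n\Big)\Phi_n\big(r^2(1-t)\big),
\]
and we put $Q_\infty(X,t)=\Phi(r^2(1-t))$. Then $Q_1\le Q_n\le Q_\infty$. Each $Q_n$ is nondecreasing in $t$ and nonincreasing in $r$ and $|z|$. Consider
\begin{equation}\label{En}
\psi-c^{-2}\M_n(\psi)=0,\qquad\M_n(\psi)=N*\big(Q_n(\cdot,\psi)\psi\big).
\end{equation}
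By a \emph{wave of order $n$} we mean a solution $(c,\psi)\in(0,\infty)\times(\K\setminus\{0\})$ of \eqref{En}. By \eqref{decay} and Liouville's theorem, the waves of order $\infty$ are the solitary waves. Waves of every order are positive and satisfy \eqref{decay}.

\begin{lemma}\label{lem:M}
Let $n<\infty$, and let $E$ be the closure of $\K-\K$ in the supremum norm.
\begin{enumerate}[label=(\roman*)]
\item $\M_n\colon\K\to\K$ is continuous and compact, and $\M_n(\psi)=\LL_n\psi+O(\|\psi\|^2)$. Here $\LL_n\psi=N*(Q_n(\cdot,0)\psi)$ is a compact operator on $E$ which preserves $\K$.
\item The spectral radius $\gamma_n^2$ of $\LL_n$ satisfies $0<\gamma\le\gamma_n\le c_*$, with $\gamma$ independent of $n$. Every wave of order $n$ has $c\ge\gamma_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
A convolution of radially nonincreasing functions is radially nonincreasing. Applying this separately in $x$ and in $z$ shows that $\K$ is preserved. The sources have a fixed compact support, so on bounded sets the potentials are bounded in $C^1$ and uniformly $O(\jap X^{-3})$. Since $\Phi_n$ is Lipschitz continuous, (i) follows.

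Fix $\psi_0\in\K\setminus\{0\}$ with compact support. Pointwise, $\LL_n\psi_0\ge\LL_1\psi_0\ge\gamma^2\psi_0$ for some $\gamma>0$, and iteration gives $\gamma_n\ge\gamma$. The Krein--Rutman theorem provides $\zeta\in\K\setminus\{0\}$ with $-\gamma_n^2\Delta\zeta=Q_n(\cdot,0)\zeta$. Testing with $\zeta$ and using \eqref{poinc} gives $\gamma_n\le c_*$. For a wave of order $n$,
\[
\frac{c^2}{\gamma_n^2}\int Q_n(\cdot,0)\psi\zeta\,dX=\int Q_n(\cdot,\psi)\psi\zeta\,dX\ge\int Q_n(\cdot,0)\psi\zeta\,dX>0.\qedhere
\]
\end{proof}

\section{A priori estimates}\label{sec:apriori}
\subsection{Flow force and amplitude}
Let $F_n(X,t)=\int_0^tQ_n(X,\tau)\tau\,d\tau$.

\begin{lemma}\label{lem:force}
For every wave of order $n\le\infty$ and every $z$,
\begin{equation}\label{force}
c^2\int_{\R^4}\big(|\nabla_x\psi|^2-\psi_z^2\big)\,dx\le2\int_{\R^4}F_n(X,\psi)\,dx,
\end{equation}
with equality if $n=\infty$.
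\end{lemma}
\begin{proof}
By \eqref{decay}, the left-hand side minus the right-hand side is a continuous even function of $z$ which tends to zero at infinity. Multiplying the equation by $\psi_z$ and integrating in $x$ shows that its distributional derivative is $-2\int(\partial_zF_n)(X,\psi)\,dx$. This is nonnegative for $z>0$, and zero if $n=\infty$.
\end{proof}

\begin{lemma}\label{lem:amp}
Every wave of order $n\le\infty$ satisfies
\begin{equation}\label{lower}
a\ge1-c_*^2/c^2 .
\end{equation}
There are $C_0,R_0,n_0$, depending only on $\Phi$, such that $a\le C_0$ whenever $n\ge\max\{n_0,cR_0\}$.
\end{lemma}
\begin{proof}
If $a<1$, then \eqref{poinc} gives
\[
c^2\int|\nabla\psi|^2\,dX\le\int\Phi\big((1-a)r^2\big)\psi^2\,dX\le\frac{c_*^2}{1-a}\int|\nabla\psi|^2\,dX,
\]
which is \eqref{lower}. Choose $n_0$ with $\Phi_n(0)\ge\Phi_0/2$ for $n\ge n_0$, and $R_0$ such that the first Dirichlet eigenvalue of the ball $B_{R_0}\subset\R^5$ is less than $\Phi_0/2$. The positive function $v(X)=\psi(cX)$ solves $-\Delta v=Qv$ with $0\le Q\le\Phi_0$. If $v\ge1$ on $B_{R_0}$, then $Q\ge\Phi_0/2$ there, which is impossible by the choice of $R_0$. Hence $\inf_{B_{R_0}}v<1$, and Harnack's inequality bounds $v(0)$.
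\end{proof}

\subsection{A condition for breakdown}\label{sec:stag}
By \eqref{vel2}, the axial velocity of a solitary wave in the moving frame is $-c(1-\psi-r\psi_r/2)$. In view of Lemma~\ref{lem:basic}, the amplitude determines the flow pattern as follows.
\begin{itemize}
\item If $a<1$, this velocity is negative everywhere, and all streamlines run from $z=+\infty$ to $z=-\infty$.
\item If $a=1$, the origin is a stagnation point, and the axial velocity is negative everywhere else.
\item If $a>1$, the set $\{\psi>1\}\subset\R^3$ is a bounded star-shaped domain, whose boundary is a $C^1$ stream surface. We call it the \emph{bubble}. Its two poles are stagnation points, and the flow on the axis between them is reversed.
\end{itemize}
Define $c_b>0$ by
\[
c_b^2=\frac12\int_0^\infty\Phi(s)\,ds=2\int_0^\infty\frac{V(r)^2}r\,dr .
\]
At this speed $c^2/2$ equals the pressure drop across the column. The same balance underlies the heuristic breakdown criterion of \cite{BCH}.

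\begin{theorem}\label{thm:breakdown}
Every solitary wave with $c\ge c_b$ has a bubble, and its amplitude satisfies
\begin{equation}\label{poho}
a^{-2}\le\frac25+\frac{4c_b^2}{c^2}.
\end{equation}
\end{theorem}
\begin{proof}
Suppose that $a\le1$. On $z=0$ we use the variable $s=r^2$, for which $dx=\pi^2s\,ds$, and put $\eta(s)=s\psi$. Then $S=s-\eta$ is an increasing bijection of $[0,\infty)$; let $\sigma$ be its inverse. We have
\[
\int_{\R^4}|\nabla_x\psi|^2\,dx=4\pi^2\int_0^\infty\eta'^2\,ds,\qquad sF_\infty(X,\psi)=\int_{S(s)}^s\Phi(\tau)\Big(1-\frac\tau s\Big)\,d\tau .
\]
As $\psi_z=0$ on $z=0$, Lemma~\ref{lem:force} and Fubini's theorem give
\[
2c^2\int_0^\infty\eta'^2\,ds=\int_0^\infty\Phi(\tau)\int_\tau^{\sigma(\tau)}\Big(1-\frac\tau s\Big)\,ds\,d\tau .
\]
For $\tau>0$ the inner integral is less than $(\sigma-\tau)^2/\sigma=\eta(\sigma)^2/\sigma$. By the Cauchy--Schwarz inequality, this is at most $\int_0^\infty\eta'^2\,ds$. Hence $c<c_b$, which proves the first assertion.

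Now let $a>1$, and write $F(r,t)=F_\infty(X,t)$ and $\mathcal E=\int|\nabla\psi|^2\,dX$. Since $F$ is nonincreasing in $r$, for $k\ge1$ we have
\[
\int F(r,\psi(kX))\,dX=k^{-5}\int F(r/k,\psi)\,dX\ge k^{-5}\int F(r,\psi)\,dX .
\]
We differentiate at $k=1$. This is allowed by \eqref{decay} and because $F(r,\cdot)$ is differentiable at $\psi(X)$ for almost every $X$, as $\psi_z\ne0$ for $z\ne0$. Together with Rellich's identity $\int\Delta\psi\,X\cdot\nabla\psi\,dX=\frac32\mathcal E$, we obtain
\[
\tfrac32c^2\mathcal E\le5\int F(r,\psi)\,dX .
\]
For $0\le t\le1$ we have $F(r,t)\le t^2\int_0^1\Phi(r^2(1-\tau))\,d\tau\le2c_b^2t^2/r^2$. Therefore
\[
F(r,\psi)\le\frac{2c_b^2\psi^2}{r^2}+\frac{\Phi_0}2(\psi^2-1)_+\le\frac{2c_b^2\psi^2}{r^2}+\frac{1-a^{-2}}2\Phi(S)\psi^2 .
\]
Hardy's inequality in $\R^4$ gives $\int\psi^2r^{-2}\,dX\le\mathcal E$. Using \eqref{energy}, we conclude that $\frac32c^2\le10c_b^2+\frac52(1-a^{-2})c^2$, which is \eqref{poho}.
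\end{proof}

\subsection{Compactness}
The following result covers both the removal of the truncation and the limit of large speeds.

\begin{proposition}\label{prop:compact}
Let $(c_j,\psi_j)$ be waves of order $n_j\le\infty$, where $n_j\to\infty$ and $c_j\to c\in(c_*,\infty]$. If $c=\infty$, assume that $n_j=\infty$ for all $j$. Then a subsequence of $v_j(X)=\psi_j(c_jX)$ converges uniformly and in $C^1_\loc$ to some $v\in\K\setminus\{0\}$ with
\[
-\Delta v=P(r,v)v,\qquad P(r,t)=\begin{cases}\Phi\big(c^2r^2(1-t)\big),&c<\infty,\\ \Phi_0\mathbf 1_{\{t>1\}},&c=\infty.\end{cases}
\]
In particular, if $c<\infty$, a subsequence of $(c_j,\psi_j)$ converges in $\R\times\K$ to a solitary wave.
\end{proposition}
\begin{proof}
\emph{Step 1: local limit.} We have $-\Delta v_j=Q^jv_j$ with $Q^j=Q_{n_j}(c_jX,v_j)\in[0,\Phi_0]$, and $v_j\le C_0$ for large $j$. Along a subsequence, $v_j\to v$ in $C^1_\loc$ and $Q^j\rightharpoonup Q$ weakly-$*$, so that $-\Delta v=Qv$. Both $v$ and $Q$ are even in $z$ and nonincreasing in $r$ and $|z|$. By \eqref{lower} and Harnack's inequality $v>0$, and if $c=\infty$ then $v(0)>1$ by \eqref{poho}. Monotonicity of $\Phi$ gives
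\begin{equation}\label{sandwich}
P(r,v-)\le Q\le P(r,v+)\qquad\text{a.e.},
\end{equation}
where the one-sided limits are taken in the second argument.

\emph{Step 2: decay in $r$.} The function $\lim_{r\to\infty}v(r,z)$ is a locally uniform limit of translates of $v$. It is thus superharmonic, that is, concave in $z$. Being bounded, it is a constant $k$. Suppose that $k\ge1$. Then $v\ge1$, and if $c=\infty$ the strong maximum principle even gives $v>1$. In both cases $Q=\Phi_0$ by \eqref{sandwich}. But $-\Delta v=\Phi_0v$ has no positive solution on $B_{R_0}$. Hence $k<1$.

By monotonicity, there are therefore $R,\theta>0$ such that $v_j\le1-\theta$ for $r\ge R$, all $z$ and all large $j$. It follows that
\[
Q^j\le\bar Q(r)=\Phi_0\mathbf 1_{\{r<R\}}+\Phi(\theta c_*^2r^2),
\]
where $\bar Q\in L^1(\R^4)$ and $\bar Q\le C\jap r^{-4}$. Now $v_j\le C_0N*\bar Q$, and $N*\bar Q$ is the four-dimensional Newtonian potential of $\bar Q$. Newton's theorem and interior estimates give, uniformly in $j$,
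\begin{equation}\label{radial}
v_j+\jap r|\nabla v_j|\le C\jap r^{-2}.
\end{equation}

\emph{Step 3: decay in $z$.} Let $w(x)$ and $W(x)$ be the monotone limits of $v$ and $Q$ as $z\to\infty$. The translates of $v$ converge to $w$ in $C^1_\loc$. Thus $-\Delta_xw=Ww$, and $W\ge P(r,w-)$ by \eqref{sandwich}. We rescale \eqref{force} and let first $j\to\infty$ and then $z\to\infty$, using \eqref{radial} and dominated convergence. This yields
\[
\int_{\R^4}|\nabla w|^2\,dx\le2\int_{\R^4}\int_0^wP(r,t)t\,dt\,dx\le\int_{\R^4}Ww^2\,dx=\int_{\R^4}|\nabla w|^2\,dx .
\]
Suppose that $w\not\equiv0$, so that $w>0$. Equality forces $P(r,t)=W(r)$ for almost every $r$ and all $t\in(0,w(r))$. Letting $t\to0$, we get $W=\Phi(c^2r^2)$ a.e.\ if $c<\infty$, and $W=0$ if $c=\infty$. By \eqref{poinc} and $c>c_*$, in either case $\int Ww^2\,dx<\int|\nabla w|^2\,dx$. This is a contradiction, so $w=0$.

\emph{Step 4: conclusion.} We have shown that $v\in\K$. Since $v_j\in\K$, locally uniform convergence implies uniform convergence. As in Lemma~\ref{lem:basic}, $v_z<0$ for $z>0$. For each $r>0$, the value $v(r,z)$ is therefore a jump point of $P(r,\cdot)$ for only countably many $z$, and \eqref{sandwich} gives $Q=P(r,v)$ a.e.
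\end{proof}

\section{Limiting waves}\label{sec:limits}
\subsection{Nearly critical speeds}
By \eqref{ass}, the constants
\[
I=\int_{\R^4}q\varphi^2\,dx,\qquad\beta=\pi^2\int_0^\infty s^2\varphi(\sqrt s)^3\,(-d\Phi(s))
\]
are positive and finite. For small $a>0$, let $\ell$ be the large solution of
\begin{equation}\label{ell}
\beta a=12\pi^2\alpha^2c_*^2\,\frac{\log\ell}{\ell^2}.
\end{equation}

\begin{theorem}\label{thm:small}
Along every sequence of solitary waves with $c\to c_*$ we have $a\to0$,
\[
\frac{c^2-c_*^2}a\to\frac{2\beta c_*^2}{3I},\qquad\sup_{\R^5}\Big|\frac\psi a-\varphi(r)\sech^2\frac z\ell\Big|\to0,
\]
and $\vec u-V\vec e_\vartheta\to0$ in $L^2(\R^3)$. If the vorticity of the column is a Schwartz function on $\R^2$, the last convergence holds in $H^k(\R^3)$ for every $k$.
\end{theorem}
\begin{proof}
We omit the index of the sequence and pass to subsequences freely. Put $\delta=c^2-c_*^2$, $A(z)=\psi(0,z)$ and $f=\Phi(S)\psi$. By \eqref{lower}, $0<\delta\le c^2a$.

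\emph{Step 1: the radial profile.} If $a$ did not tend to zero, a local limit of $\psi$ would be a positive solution of $-c_*^2\Delta v=Qv$. As in \eqref{sandwich}, right-continuity of $\Phi$ would give $Q\ge\Phi(r^2(1-v))$, contradicting Lemma~\ref{lem:liouville}. So $a\to0$, and we may assume that $a\le1/2$.

By Harnack's inequality, the functions $\psi(x,z_0+z)/A(z_0)$ are precompact in $C^1_\loc$ for any choice of the points $z_0$. Their limits are positive solutions of $-c_*^2\Delta v=qv$. Hence, by Lemma~\ref{lem:liouville},
\begin{equation}\label{profile}
\frac{\psi(x,z_0+z)}{A(z_0)}\to\varphi(x)\quad\text{locally uniformly in $(x,z)$, uniformly in $z_0$.}
\end{equation}
Since $\psi\le A(z)$ and $f\le\Phi(r^2/2)A(z)$, it follows that, uniformly in $z$,
\begin{equation}\label{moments}
\frac{f(\cdot,z)}{A(z)}\to q\varphi\ \text{ in }L^1(\R^4),\qquad\int_{\R^4}q\varphi\psi\,dx=(I+o(1))A .
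\end{equation}
For fixed $z$, let $\sigma$ again be the inverse of $s=r^2\mapsto S$. Then $\sigma(\tau)-\tau=\sigma\psi(\sqrt\sigma,z)\le2\tau A$, and $(\sigma(\tau)-\tau)/A\to\tau\varphi(\sqrt\tau)$. Fubini's theorem and dominated convergence give, uniformly in $z$,
\[
\int_{\R^4}(f-q\psi)\varphi\,dx=\pi^2\int_0^\infty\int_\tau^{\sigma(\tau)}\psi\varphi s\,ds\,(-d\Phi(\tau))=(\beta+o(1))A^2 .
\]
The function $m(z)=c^2\int_{\R^4}\psi\varphi\,dx$ is finite by \eqref{decay}. Testing \eqref{main} with $\varphi$, we obtain
\begin{equation}\label{m}
m''=\frac\delta{c_*^2}(I+o(1))A-(\beta+o(1))A^2\qquad\text{uniformly in }z .
\end{equation}

\emph{Step 2: the limit equation.} Since $c^2\psi=N*f$,
\begin{equation}\label{mK}
m(z)=\int_\R\int_{\R^4}K(x',z-z')f(x',z')\,dx'\,dz',
\end{equation}
where $K(x',t)=\int_{\R^4}N(x-x',t)\varphi(x)\,dx$. This kernel is even in $t$ and decreasing in $|t|$ and $|x'|$, and
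\[
K(0,t)=\frac14\int_0^\infty\frac{\varphi r^3\,dr}{(r^2+t^2)^{3/2}} .
\]
Using \eqref{alpha}, we see that
\begin{equation}\label{K}
K\le\frac C{1+|t|},\qquad|K_t|\le\frac{3K}{|t|},\qquad\lim_{|t|\to\infty}|t|K(x',t)=\frac\alpha4,
\end{equation}
the limit being locally uniform in $x'$.

Let $z_0$ be any sequence of points. By Helly's theorem we may assume that $A(z_0+\ell Z)/a\to B(Z)$ pointwise. We may also assume that $6\delta I/(c_*^2\beta a)\to\lambda\in[0,\infty)$. We claim that, in the sense of distributions,
\begin{equation}\label{kdv}
B''=\lambda B-6B^2 .
\end{equation}
Fix $L>1$ and consider \eqref{mK} at $z=z_0+\ell Z$ with $|Z|<L$. By the bound on $K_t$, the region $|z'-z_0|>2L\ell$ contributes a constant independent of $Z$, plus $O(a)$. The remaining region contributes $O(a\log\ell)$, uniformly in $Z$. Within it, for fixed large $T$, the points with $|z-z'|<T$ or $|z-z'|>\ell/T$ contribute only $O(a\log(LT))$. For $T<|z-z'|<\ell/T$ and almost every $Z$, we get from \eqref{alpha}, \eqref{moments} and \eqref{K} that
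\[
\int_{\R^4}K(x',z-z')f(x',z')\,dx'=\frac{a}{|z-z'|}\big(\pi^2\alpha^2c_*^2B(Z)+e\big),
\]
where $e\to0$ uniformly in $z'$ as first $c\to c_*$ and then $T\to\infty$. Hence, after subtracting constants,
\[
\frac{m(z_0+\ell Z)}{a\log\ell}\to2\pi^2\alpha^2c_*^2B(Z)\qquad\text{boundedly a.e.\ on }(-L,L).
\]
Differentiating twice and inserting \eqref{m} and \eqref{ell} gives \eqref{kdv}.

\emph{Step 3: no loss of height at the crest.} Take $z_0=0$. We show that $B(Z)\to1$ as $Z\to0$. Each $f(x',\cdot)$ is even and nonincreasing in $|z|$, hence a positive superposition of indicator functions of intervals $(-\tau,\tau)$. By \eqref{mK}, such an interval enters $m(0)-m(2T)$ with the weight
\[
\int_{-\tau}^\tau\big(K(x',t)-K(x',2T-t)\big)\,dt\ge0 .
\]
By \eqref{K}, this weight is at least $C^{-1}\log T$ if $|x'|<1$, $T/2\le\tau\le T$ and $T\ge T_0$, where $T_0$ is a large constant. On the other hand, $m$ is even and $|m''|\le Ca^2$. Thus $b(z)=\int_{|x'|<1}f(x',z)\,dx'$ satisfies
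\[
b(T/2)-b(T)\le\frac{Ca^2T^2}{\log T},\qquad T\ge T_0 .
\]
Fix $Z>0$ and sum over $T=2^{-k}Z\ell\ge T_0$, $k\ge0$. By \eqref{ell}, we eventually have $b(T_0)-b(Z\ell)\le CaZ^2$. By \eqref{profile} and \eqref{moments}, this gives $1-B(Z)\le CZ^2$ in the limit.

\emph{Step 4: identification.} Thus $B\ge0$ is a classical even solution of \eqref{kdv} with $B(0)=1$, nonincreasing for $Z>0$. It converges to an equilibrium as $Z\to\infty$. If that equilibrium is $0$, conservation of $B'^2-\lambda B^2+4B^3$ gives $\lambda=4$ and $B=\sech^2$. Otherwise it is the centre $\lambda/6>0$, and then $B\equiv1$ and $\lambda=6$.

In the second case choose $z_0>0$ with $A(z_0)=a/2$, so that $z_0/\ell\to\infty$. Step 2 then produces a nonincreasing solution of $B''=6B-6B^2$ on $\R$ with values in $[0,1]$ and $B(0)=1/2$. It would converge to the centre $1$ as $Z\to-\infty$, which is impossible. So $\lambda=4$ and $B=\sech^2$. Together with \eqref{profile} and monotonicity in $r$ and $|z|$, this proves the two displayed limits.

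\emph{Step 5: Sobolev norms.} We have $m''\in L^1(\R)$ by \eqref{decay}, and $m$ is bounded, so $\int m''\,dz=0$. Hence \eqref{m} gives $\int A^2\,dz=(\frac23+o(1))a\int A\,dz$. Splitting at the level $a/2$, we also have $\int A^2\,dz\le\frac a2\int A\,dz+Ca^2\ell$. Therefore
\[
\int_{\R^5}\Phi(S)\psi^2\,dX\le C\int_\R A^2\,dz\le Ca^2\ell\to0,
\]
and \eqref{energy} yields the convergence in $L^2$.

In the Schwartz case, $\Gamma'$ and $\Phi$ are smooth on $[0,\infty)$ and decay rapidly with all derivatives. Since $S\ge r^2/2$, Schauder estimates and Harnack's inequality give $|\nabla^k\psi|\le C_kA(z)$. The curl of $\vec u-V\vec e_\vartheta$ equals
\[
r\Gamma'(S)\psi_z\vec e_r+\frac{r\Phi(S)\psi}{2c}\vec e_\vartheta+\big(\Gamma'(S)(2-2\psi-r\psi_r)-2\Gamma'(r^2)\big)\vec e_z .
\]
It is bounded by $C_k\jap r^{-2}A(z)$ together with its derivatives up to order $k$, so it tends to zero in $H^k(\R^3)$. As $\vec u-V\vec e_\vartheta$ is divergence free, the proof is complete.
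\end{proof}

\subsection{Large speeds}
With $\varrho=\sqrt{\Phi_0}\,|X|$, let
\[
\psi_H=\begin{cases}\pi^2(\sin\varrho-\varrho\cos\varrho)/\varrho^3,&\varrho\le\pi,\\ \pi^3/\varrho^3,&\varrho\ge\pi.\end{cases}
\]
The field
\[
\vec u_H=-\frac r2\partial_z\psi_H\,\vec e_r-\frac{\sqrt{\Phi_0}}2r(\psi_H-1)_+\,\vec e_\vartheta+\Big(\psi_H+\frac r2\partial_r\psi_H\Big)\vec e_z
\]
is a Hicks--Moffatt spherical vortex \cite{Hicks,Mof} of unit speed.

\begin{theorem}\label{thm:large}
Along every sequence of solitary waves with $c\to\infty$, we have $\psi(c\,\cdot)\to\psi_H$ uniformly and $c^{-1}\vec u(c\,\cdot)\to\vec u_H$ locally uniformly. In particular, $a\to\pi^2/3$, and the bubble, scaled by $1/c$, converges to the ball of radius $\pi/\sqrt{\Phi_0}$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:compact}, \eqref{vel2} and the formula for $\Gamma$ after \eqref{ext}, it suffices to show that $\psi_H$ is the only $v\in\K\setminus\{0\}$ with $-\Delta v=g$, where $g=\Phi_0v\mathbf 1_{\{v>1\}}$. Results of this kind go back to \cite{AF,Fra92}; we include the short proof by moving planes.

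We have $v=N*g$, and the support $D$ of $g$ is compact. Fix a unit vector $e$, and let $X^t$ be the reflection of $X$ in the plane $X\cdot e=t$. Consider the property that $v(X)\le v(X^t)$ for all $X\in D$ with $X\cdot e>t$. It holds for large $t$, is preserved under limits in $t$, and fails for very negative $t$. When it holds, $g(X)\le g(X^t)$ in the whole half-space $X\cdot e>t$. The formula $v=N*g$ then leaves two cases. Either $v$ is symmetric in the plane, or $v(X)<v(X^t)$ in the half-space and $e\cdot\nabla v<0$ on the plane. In the second case the property persists for slightly smaller $t$, because $D$ is compact and $v\in C^1$. So $v$ has a plane of symmetry orthogonal to $e$. This plane contains the centre of mass of $g$, which is the origin.

Thus $v$ is radial and $\{v>1\}$ is a ball. Inside the ball, $v$ is a multiple of $(\sin\varrho-\varrho\cos\varrho)/\varrho^3$. Outside, $\varrho^3v$ is constant. Matching derivatives gives $\sin\varrho=0$ on the boundary, and positivity of $v$ forces $\varrho=\pi$. Hence $v=\psi_H$.
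\end{proof}

\subsection{Examples}
\subsubsection{The Rankine vortex}
For $V=\min\{r,1/r\}$ we have $\Phi=4\cdot\mathbf 1_{\{s<1\}}$. In the core, $\varphi$ is a multiple of $J_1(2r/c_*)/r$, and matching with $\alpha/r^2$ gives Kelvin's value $c_*=2/j_{0,1}\approx0.832$. Here $j_{0,1}$ is the first zero of $J_0$. Moreover, $c_b=\sqrt2$.

\subsubsection{The Lamb--Oseen vortex}
For $V=(1-e^{-r^2})/r$ we have $\Phi(s)=4(e^{-s}-e^{-2s})/s$ and $c_b=\sqrt{2\log2}$. All waves with $a\le1$ are smooth. By Theorem~\ref{thm:small} and Theorem~\ref{thm:main} below, this vortex has axisymmetric perturbations which are arbitrarily small in any given $H^k(\R^3)$ and travel forever without change of shape. In both examples the radius of the bubble is asymptotic to $\pi c/2$.

\section{Global bifurcation}\label{sec:global}
We use the version of Rabinowitz' theorem for cones, which is due to Dancer \cite{Dan}; see also \cite[Section 18]{Ama}.

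\begin{theorem}\label{thm:dancer}
Let $\K$ be a closed convex cone in a Banach space $E$, with $\K\cap(-\K)=\{0\}$ and $\K-\K$ dense. Let $\M\colon\K\to\K$ be continuous and compact. Suppose that $\M(\psi)=\LL\psi+o(\|\psi\|)$ as $\psi\to0$, where $\LL$ is a compact linear operator which preserves $\K$ and has spectral radius $\rho>0$. Then the closure of
\[
\{(\mu,\psi)\in[0,\infty)\times(\K\setminus\{0\}):\psi=\mu\M(\psi)\}
\]
has an unbounded connected component containing $(1/\rho,0)$.
\end{theorem}

We also use Whyburn's lemma \cite{Why}: if no connected subset of a compact Hausdorff space meets both of two given closed sets, then the space splits into two disjoint closed parts, each containing one of them. Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{ass}. A solitary wave of speed $c$ exists if and only if $c>c_*$. More precisely, there is a connected set $\Cc\subset(c_*,\infty)\times\K$ of solitary waves, each a finite-energy perturbation of the column, with the following properties.
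\begin{enumerate}[label=(\roman*)]
\item Every speed $c\in(c_*,\infty)$ and every amplitude $a\in(0,\pi^2/3)$ occurs on $\Cc$.
\item $\Cc$ bifurcates from the column at $c=c_*$, with the asymptotics of Theorem~\ref{thm:small}.
\item $\Cc$ contains a wave with exactly one stagnation point, which lies on the axis. Its speed belongs to $(c_*,c_b)$, and every wave with $c\ge c_b$ has a bubble.
\item As $c\to\infty$, the rescaled waves converge to the Hicks--Moffatt vortex as in Theorem~\ref{thm:large}.
\end{enumerate}
\end{theorem}
\begin{proof}
Necessity of $c>c_*$ and finiteness of the energy are part of Lemma~\ref{lem:basic}. Let $\Sigma$ be the set of all solitary waves. Fix $c_*<c_-<c_+<\infty$. By Proposition~\ref{prop:compact}, the set $\Sigma'=\Sigma\cap\{c_-\le c\le c_+\}$ is compact. We first show that a connected subset of $\Sigma'$ meets both $\{c=c_-\}$ and $\{c=c_+\}$.

Apply Theorem~\ref{thm:dancer} to \eqref{En} with $\mu=c^{-2}$. By Lemma~\ref{lem:M}, we obtain a connected set $\Cc_n$ of solutions which starts at the speed $\gamma_n\le c_*$ and on which $\mu\le\gamma_n^{-2}$. So the amplitude is unbounded on $\Cc_n$. For $n\ge\max\{n_0,c_+R_0\}$, Lemma~\ref{lem:amp} shows that $\Cc_n$ contains points with $c>c_+$. By \eqref{lower}, all its points with $c\ge c_-$ are nontrivial.

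If our claim failed, $\Sigma'$ would split into disjoint compact sets $\Sigma_\pm\supset\Sigma'\cap\{c=c_\pm\}$, possibly empty. Take open neighbourhoods $U_\pm$ of them with disjoint closures. By Proposition~\ref{prop:compact}, for large $n$ every wave of order $n$ with $c_-\le c\le c_+$ lies in $U_-\cup U_+$, and in $U_\pm$ if $c=c_\pm$. Then the points of $\Cc_n$ with $c\le c_-$, together with those in $U_-\cap\{c_-\le c\le c_+\}$, form a nonempty proper subset which is open and closed in $\Cc_n$. This is a contradiction.

Now compactify $\Sigma$ by adding two points $p_*$ and $p_\infty$, corresponding to $c\to c_*$ and $c\to\infty$. By what we have just shown, no splitting into disjoint closed sets separates them. So they lie in a compact connected set, and by Zorn's lemma in a minimal one, $Y$. We claim that $\Cc=Y\setminus\{p_*,p_\infty\}$ is connected. Suppose that it is the union of disjoint nonempty relatively open sets $O_1$ and $O_2$. By minimality and Whyburn's lemma, each $Y\setminus O_i$ splits into two disjoint closed parts, one containing $p_*$ and the other $p_\infty$. The sets $Y\setminus O_1$ and $Y\setminus O_2$ cover $Y$ and meet only in these two points. Hence $Y$ splits too, which is absurd.

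Both added points lie in the closure of $\Cc$, so every speed in $(c_*,\infty)$ occurs. Theorems~\ref{thm:small} and~\ref{thm:large} give (ii) and (iv), and show that the continuous function $a$ takes every value in $(0,\pi^2/3)$ on $\Cc$. In particular it takes the value $1$, and (iii) follows from Section~\ref{sec:stag}.
\end{proof}

Finally, we turn to a pipe $\{r<R\}$, the setting of \cite{Ben67,LK}. Solitary waves are defined as before, with \eqref{main} posed in $\{|x|<R\}\times\R$ and $\psi=0$ on the wall. The classification by amplitude in Section~\ref{sec:stag} is unchanged.

\begin{theorem}
Assume \eqref{ass} and that $\Phi$ is not constant on $[0,R^2)$. Then there is a connected set of solitary waves in the pipe on which the amplitude takes every positive value. In particular, it contains waves without stagnation, a wave with a single stagnation point, and waves with a bubble.
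\end{theorem}
\begin{proof}
Define $c_*$ and $\varphi$ with $H^1_0(\{|x|<R\})$ in place of $\dot H^1(\R^4)$, and replace convolution with $N$ by the Dirichlet Green operator of the cylinder. This operator preserves the monotonicity in $r$ and $|z|$, by the maximum principle for $\psi_{x_1}$ in $\{x_1>0\}$ and $\psi_z$ in $\{z>0\}$; note that $\psi_r\le0=\psi_z$ on the wall. Lemmas~\ref{lem:M} and~\ref{lem:force} then hold with the same proofs. So the amplitude takes all positive values on $\Cc_n$.

Consider waves of order $n_j\to\infty$, where $n_j=\infty$ is allowed, with amplitudes tending to some $a\in(0,\infty)$. By the maximum principle, $c_j^2\le\Phi_0/\lambda_1$, where $\lambda_1$ is the first Dirichlet eigenvalue of $\{|x|<R\}$. A positive solution of $-c^2\Delta v=Qv$ with $Q\ge\Phi(r^2(1-v))$ must have $c>c_*$. Indeed, its existence gives $c^2\int|\nabla\zeta|^2\ge\int Q\zeta^2$ for $\zeta\in H^1_0$. If $c\le c_*$, the choice $\zeta=\varphi\chi(|z|/k)$ with $k\to\infty$ yields $Q=q$, which is excluded as in Lemma~\ref{lem:liouville}, now with $s_0\in(0,R^2)$.

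Together with Lemma~\ref{lem:M}(ii), this shows first that the $c_j$ are bounded away from zero, and then that every local limit has a speed $c>c_*$. Steps 3 and 4 of Proposition~\ref{prop:compact} apply on the bounded cross-section, without rescaling, and give a subsequence converging uniformly to a solitary wave. The topological argument in the proof of Theorem~\ref{thm:main}, with $a\in(0,\infty)$ in place of $c\in(c_*,\infty)$, completes the proof.
\end{proof}

\end{document}
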